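\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\V{\mathbb V}
\def\VV{\mathbf V}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\fg{\mathfrak g}\def\fp{\mathfrak p}\def\fu{\mathfrak u}\def\ff{\mathfrak f}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\SU{\mathrm{SU}}
\def\U{\mathrm U}\def\Sym{\mathrm{Sym}}\def\Ad{\operatorname{Ad}}
\def\Hom{\operatorname{Hom}}\def\Ind{\operatorname{Ind}}\def\Gal{\operatorname{Gal}}

\begin{document}
\title[Hodge classes and Shimura curves]{Hodge classes and the factorization of
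quaternionic cohomology over Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize the Jacquet--Langlands correspondence between quaternion algebras with
different archimedean ramification by Galois invariant Hodge classes. Consider a
non-dihedral Hilbert newform with trivial character and weights at least $8$, which is
discrete series at some finite place. Its part of the cohomology of any quaternionic or
Hilbert modular variety is isomorphic to a tensor product of its parts of the cohomology of
Shimura curves. A single rational isomorphism respects the Hodge structures and all the
$\ell$-adic Galois actions. The result is unconditional.
\end{abstract}
\maketitle

\section{Introduction}

The Jacquet--Langlands correspondence produces Tate classes on products of quaternionic
Shimura varieties. One would like to know that they come from algebraic cycles, or at
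least from Hodge classes. Ichino and Prasanna \cite{IP} found such a Hodge class for two
quaternion algebras that are split at the same real places. In this article the algebras may be
split at different real places, so that the varieties being compared have different
dimensions.

\subsection{The main theorem}
Let $F$ be a totally real field of degree $n$, with set of real places $\Sigma_\infty$ and Galois
closure $F^c\subset\C$. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_F)$ with
trivial central character, attached to a Hilbert newform of even weight $k=(k_v)$. Let
$L\subset\mathbb R$ be its field of rationality. For a finite place $\lambda$ of $L$, write
$\rho_\lambda$ for the Galois representation of $\pi$ and $\rho_\lambda^v$ for its conjugate
by $v\in\Sigma_\infty$.

Let $B$ be a quaternion algebra over $F$ to which $\pi$ transfers, split at a non-empty set
$\Sigma_B$ of $d$ real places. We allow $B=\mathrm M_2(F)$. As in \cite[\S3]{IP}, put
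\[
 H_B=\Hom\bigl(\pi_B^f,\,H^d(\mathrm{Sh}_B,\V_k)\bigr).
\]
This is an $L$-vector space of dimension $2^d$, with a Hodge structure of weight $d$ and a Galois
action on each completion. By \cite{BL,Ca,Re,Ne}, the Galois group of the reflex field acts
by tensor induction. In particular
\begin{equation}\label{eq:ti}
 H_{B,\lambda}\simeq\bigotimes_{v\in\Sigma_B}\rho^v_\lambda
 \qquad\text{as representations of }\Gal(\overline\Q/F^c).
\end{equation}

The theorem of \cite{IP} concerns non-isomorphic algebras with
$\Sigma_{B_1}=\Sigma_{B_2}\ne\Sigma_\infty$. It gives an isomorphism of Hodge structures
$H_{B_1}\simeq H_{B_2}$, which is Galois equivariant if Kottwitz's conjecture holds. In that
situation $\pi$ is discrete series at some finite place, and we keep this assumption.
For each real place $v$ we can then choose an algebra, split at $v$ and at no other real
place, to which $\pi$ transfers. Let $H_v$ be the resulting two-dimensional piece of the
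cohomology of a Shimura curve.

Say that $\pi$ is \emph{in general position} if, for every $\lambda$, no two of the
$\Ad\rho_\lambda^v$ are isomorphic on an open subgroup. By comparing Hodge--Tate weights one
sees that this holds, for example, when the $k_v$ are distinct.

\begin{mthm}\label{thm}
Suppose that $\pi$ is not dihedral, that it is discrete series at some finite place, and that
$k_v\ge8$ for all $v$. For every $B$ as above there is an $L$-linear isomorphism
\[
 \xi:\bigotimes_{v\in\Sigma_B}H_v\longrightarrow H_B
\]
with the following two properties.
\begin{enumerate}
\item It is an isomorphism of Hodge structures.
\item For every $\lambda$, the map $\xi_\lambda$ is $\Gal(\overline\Q/F_\pi)$-equivariant. Here
$F_\pi$ is a finite extension of $F^c$ depending only on $\pi$, and $F_\pi=F^c$ if $\pi$ is in
general position.
\end{enumerate}
\end{mthm}

By a Tate class we mean a $\lambda$-adic class fixed by an open subgroup of the Galois group.

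\begin{mcor}\label{cor}
Let $\pi$ be as in Theorem \ref{thm} and let $B_1,\dots,B_r$ be algebras as above. Suppose that each
real place $v$ splits exactly $2m_v$ of them, and put $m=\sum m_v$. Then
$(H_{B_1}\otimes\dots\otimes H_{B_r})(m)$ contains a space of Hodge classes, of dimension
$\prod_v\frac1{m_v+1}\binom{2m_v}{m_v}$ over $L$, which are fixed by $\Gal(\overline\Q/F_\pi)$ for all
$\lambda$. If $\pi$ is in general position, they span all the Tate classes.
\end{mcor}

The case $r=2$ is the one considered in \cite{IP}. For these $\pi$ it now needs neither Kottwitz's
conjecture nor a ramified real place. In general position the class is invariant over the reflex field,
since it spans the only line of Tate classes. The first new case is $r=3$, with
$\Sigma_{B_3}=\Sigma_{B_1}\sqcup\Sigma_{B_2}$. For real quadratic $F$ it compares a Hilbert modular
surface with a product of two Shimura curves.

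\subsection{Outline of the proof}
Fix a division algebra $B$ and put $\Sigma=\Sigma_B$. We embed one unitary group $U$ in two
groups of type $D_6$, whose real forms are, up to isogeny, as follows.
\[
\begin{array}{c|ccc}
 & G & U & G'\\ \hline
 v\in\Sigma & \SO(10,2) & \U(5,1) & \SO^*(12)\\
 v\notin\Sigma & \SO^*(12) & \U(3,3) & \SO^*(12)
\end{array}
\]
This gives morphisms of Shimura varieties $Y\leftarrow Y_U\rightarrow Y'$. The boundary of $Y'$
contains the Hilbert modular variety, in which all real places play the same role. The boundary of $Y$ is a
product of $\mathrm{Sh}_B$ and a variety that involves only the places outside $\Sigma$.

On $Y$ and on $Y'$ there are classes of low degree which are attached to $\pi$ and are determined by their
boundary values (\S\ref{s:boundary}). We restrict them to $Y_U$ and pair them there. To see that the
pairing is non-zero, we compute a Fourier--Jacobi coefficient by means of triality
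(\S\ref{s:theta}), descend a tower of theta lifts (\S\ref{s:nonvanishing}), and solve a branching
problem at the real places (\S\ref{s:local}). The pairing then shows that $H_B$ is a tensor factor of
the cohomology of the Hilbert modular variety (\S\ref{s:proof}).

\begin{rem}
Part (1) is a version of Oda's conjecture \cite{Od}; see \cite{DF} for a recent discussion.
Related factorizations of periods were obtained from $L$-values by Harris \cite{Ha} and Yoshida
\cite{Yo}. As \cite[\S1.1]{IP} observes, period relations seem to give no information on the Galois
action. The point of Theorem \ref{thm} is that the same map satisfies (1) and (2). This is also
what the plectic philosophy \cite{NS} leads one to expect.
\end{rem}

\begin{rem}
We take from \cite{IP} the idea of passing through non-tempered cohomology of a larger
Shimura variety. The representation we use on $G$ is a residual analogue of Ikeda's lift \cite{Ik}, and
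its local Fourier--Jacobi modules are of the kind studied by Weissman \cite{We}. Twisting theta lifts by
triality is a known device; see \cite{CG}. The treatment of the boundary follows Harder and
Schwermer \cite{Sch}.
\end{rem}

\begin{rem}
The theorem falls short of what is expected in two ways. First, it does not cover dihedral forms or
weights below $8$. Our auxiliary representations are not cohomological if some $k_v<6$, and we
exclude $k_v=6$ in order to use \S\ref{ss:coh}. Second, we do not prove that $\xi$ is algebraic, or even
absolutely Hodge. When $\Sigma\neq\Sigma_\infty$ the variety $Y$ is not of abelian type, and we have no
motivic construction of its local systems.
\end{rem}

\section{Shimura varieties, local systems, and realizations}

We write $[G]=G(F)\backslash G(\A)$, where $\A=\A_F$. Parabolic induction is normalized. In a Satake
parameter, $[j]$ stands for $|\cdot|^{(j-1)/2}\oplus\dots\oplus|\cdot|^{(1-j)/2}$. At a finite place $u$ where $\pi$ is
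unramified we write $\pi_u=\chi_u\times\chi_u^{-1}$; the character $\chi_u$ is unitary \cite{Bl}. From now on
$\pi$ is as in Theorem \ref{thm}.

\subsection{Realizations}\label{ss:real}
Unless stated otherwise, a Shimura variety is the quotient of a Hermitian domain by a small congruence
subgroup of a simply connected group. A rational representation of the adjoint group defines a
polarizable variation of Hodge structure on it. Canonical models exist for all Shimura data \cite{Mi}, so
the representation also defines $\ell$-adic sheaves on a model over a number field. Every complex representation is
a summand of a complexified rational one.

Apply the usual sheaf operations to these objects, both as mixed Hodge modules \cite{Sa} and as $\ell$-adic
sheaves. The resulting complex cohomology groups carry actions of:
\begin{itemize}
\item the complex points of the Tannakian group of graded polarizable mixed Hodge structures;
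\item for each $\ell$ and each embedding $\iota:\Q_\ell\to\C$, the absolute Galois group of a
finitely generated field $k_0\subset\C$.
\end{itemize}
The final argument involves finitely many varieties and morphisms, and we take $k_0$ large enough for
all of them. Let $\cG$ be the free product of the groups just listed. Pullbacks, cup products and
spectral sequences are $\cG$-equivariant, and $\cG$ multiplies cycle classes by a character.

Let $X$ be a Shimura variety for the norm one group $B^1$. Since $\pi$ is not dihedral, restriction of
functions from $\pi_B$ to $B^1$ is injective. Its image is a full near equivalence class \cite{LL,Ra}.
Hence the corresponding part $H^d(X,\V_k)_\pi$ is a sum of copies of
\[
 \cM_B=H_B\otimes_L\C .
\]
We write $\cM_v=H_v\otimes_L\C$, and $\cM_\infty=\cM_B$ for $B=\mathrm M_2(F)$. For $v\in\Sigma_B$, let
$h_v$ act on $\cM_B$ by $+1$ on the classes holomorphic at $v$ and by $-1$ on those antiholomorphic at
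$v$. The joint eigenspaces of the $h_v$ are lines.

\subsection{Cohomological representations}\label{ss:coh}
Consider a real group of type $D_m$, with complexified Cartan decomposition
$\fg=\mathfrak k\oplus\fp$ and a compact Cartan subgroup. Roots have squared length $2$. Let $x$ be a
minuscule weight, let $l$ be a positive even integer, and let $\cE$ be the representation with extreme weight
$lx$. In our cases $\cE$ is self-dual. Let $\fu_x$ be the sum of the root spaces on which $x$ is positive, and
put $R(x)=\dim\fu_x\cap\fp$.

Let $A(x)$ be the module $A_{\mathfrak q}(lx)$ of \cite{VZ} with nilradical $\fu_x$. Its lowest $K$-type
is isomorphic to the one generated by the line
\[
 w_x=\wedge^{R(x)}(\fu_x\cap\fp)\otimes\cE_{lx}\ \subset\ \wedge^{R(x)}\fp\otimes\cE .
\]
The orthogonal projection $\omega_x$ onto this $K$-type spans $H^{R(x)}(\fg,K;A(x)\otimes\cE)$.

Since $l>0$, every irreducible unitary module with cohomology for $\cE$ is an $A_{\mathfrak q}(lx)$ whose
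nilradical contains $\fu_x$, for some Weyl conjugate $x$. So such modules have no cohomology below degree
$\min_xR(x)$, and in that degree only the $A(x)$ contribute.

We also recall that
\begin{equation}\label{eq:zucker}
 H^i(Y,\cE)=H^i(\fg,K;L^2_{\mathrm{disc}}\otimes\cE)
\end{equation}
when $i$ is less than the complex codimension of the Baily--Borel boundary of $Y$ \cite{BC,Lo,SS}.

\subsection{Restriction to the boundary}
Let $P=MN$ be a maximal parabolic $F$-subgroup of the simply connected group of $Y$. Suppose that the
corresponding boundary component is the symmetric space of a normal subgroup $M'=B^1\times M''$ of $M$, with $M''$
anisotropic. For each real $v$, let $\cS_v$ be a finite $M_v$-stable set of irreducible unitary representations of
$M'_v$ whose $B^1_v$-components have weight $k_v$. Suppose that
\begin{equation}\label{eq:bound}
 \Hom_{K_v\cap M'_v}(\wedge^p\fp_v\otimes\cE_v,\sigma)=0
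 \qquad(\sigma\in\cS_v,\ p<R_v),
\end{equation}
and put $R=\sum R_v$.

\begin{lem}\label{l:boundary}
Let $\cR$ be a $(\fg,K)\times G(\A_f)$-module of automorphic forms on which the constant term map
$f\mapsto f_N$ is injective. Suppose that the functions $m\mapsto f_N(mg)$ on $[M']$ are cusp forms with
archimedean types in $\prod\cS_v$. Then, at each level, restriction to the boundary is injective on
$H^R(\fg,K;\cR\otimes\cE)$.

If moreover this subspace of $H^R(Y,\cE)$ is $\cG$-stable, there are a $\cG$-module $C$ and an equivariant
injection
\[
 \partial:H^R(\fg,K;\cR\otimes\cE)\longrightarrow H^d(X,\V_k)\otimes C .
\]
The space $C$ is a direct sum of parts indexed by the archimedean types of $M''$. A class with constant terms
in $\sigma\otimes\sigma''$ is sent to the $\sigma$-part of $H^d(X,\V_k)$ tensored with the
$\sigma''_\infty$-part of $C$.
\end{lem}

\begin{proof}
Let $j$ be the inclusion of $Y$ in its Baily--Borel compactification, and $b$ that of a stratum of type $P$.
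Pull $b^*Rj_*\cE$ back to a finite cover $X\times Y''$ of the stratum, push it forward to $X$, and sum over the
strata. This gives a complex $\mathcal L$ on $X$ with lisse cohomology sheaves $\mathcal L^q$, and an
equivariant map $H^R(Y,\cE)\to H^R(X,\mathcal L)$.

Topologically this map is restriction to arithmetic subgroups of $P$. The theorems of van Est and Kostant
describe it as follows (see \cite{Sch}, and \cite{Bo} for the last point). The class of a form goes to the class of
its constant term. The $\mathcal L^q$ come from algebraic representations of $B^1$. The spectral sequence for
$H^*(X,\mathcal L)$ degenerates. The cusp forms on $M'$ of given archimedean types contribute a direct summand.

The summand for $\prod\cS_v$ is computed by $(\fg,K)$-cochains with values in a module induced from these
types. By Frobenius reciprocity and \eqref{eq:bound}, there are no such cochains in degrees below $R$. So a
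non-zero cocycle of degree $R$ is not exact, which proves the injectivity.

Cusp forms of weight $k$ on $B^1$ contribute to $H^p(X,\mathcal L^q)$ only for $p=d$, and only through the
$\V_k$-isotypic part of $\mathcal L^q$. We may therefore take $C=\Hom(\mathcal L^{R-d},\V_k)^*$ and define $\partial$ by
evaluation. The decomposition of $C$ is Matsushima's formula for $M''$.
\end{proof}

\section{Unitary and quaternionic unitary groups}\label{s:groups}

Fix a division algebra $B$ as in the introduction and put $\Sigma=\Sigma_B$. Choose a totally definite
quaternion algebra $B_0$ to which $\pi$ transfers, and a CM extension $E/F$ that embeds in $B$ and $B_0$.
Choose $a\in F^\times$ positive exactly at the places in $\Sigma$. Define hermitian $E$-spaces and groups by
\[
 \VV_0=\langle1,a,1,a\rangle,\qquad \VV=\VV_0\oplus(\text{hyperbolic plane}),\qquad
 U_0=\U(\VV_0),\qquad U=\U(\VV).
\]
The space $\VV_0$ is anisotropic and has trivial discriminant. Multiplying the forms by a trace zero element of
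$E$ and extending scalars, we get skew-hermitian spaces
\[
 V_0=\VV_0\otimes_EB,\qquad V=\VV\otimes_EB,\qquad V'=\VV\otimes_EB'.
\]
Here $B'\supset E$ is a totally definite quaternion algebra, to be chosen in \S\ref{s:nonvanishing}. Let
$G_0$, $G$, $G'$ be the associated connected adjoint groups. We pull automorphic forms back to simply connected
covers without comment.

Over $\C$, both $U\to G$ and $U\to G'$ are given by $\GL_6\subset\SO(\C^6\oplus\C^{6*})$. The real forms are
those in the introduction. We choose complex structures for which $Y_U\to Y$ and $Y_U\to Y'$ are holomorphic.
The boundaries of $Y$ and $Y'$ have codimension $9n$.

\subsection{The group $G_0$}
One half-spin representation of $\mathrm{Spin}(V_0)$ restricts to $\SU(\VV_0)$ as
$\wedge^2\oplus\wedge^0\oplus\wedge^4$. It is defined over $F$, because $\VV_0$ has trivial discriminant. Thus
there is a quadratic form $q=q_6\oplus q_2$ with
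\[
 \mathrm{Spin}(V_0)=\mathrm{Spin}(q),\qquad \SU(\VV_0)=\mathrm{Spin}(q_6),\qquad \SO(q_2)=E^1 .
\]
The center $E^1$ of $U_0$ maps to $\SO(q_2)$ by $z\mapsto z^2$. We scale $q$ so that $q_2$ is totally positive.
Then $q$ has signature $(8,0)$ on $\Sigma$ and $(6,2)$ elsewhere. A reflection of $q$ induces an automorphism
$t$ of $G_0$ which exchanges $V_0$ with the remaining eight-dimensional representation.

Let $A_{0,v}=A(x_0)$, where $x_0$ is a weight of that remaining representation and $l=k_v-4$. For $v\in\Sigma$
it is finite-dimensional. For $v\notin\Sigma$ there are two complex conjugate choices, and $R(x_0)=3$.

\subsection{The group $G$}
It has $F$-rank one. Its parabolic subgroup $P=MN$ has $M=(B^\times\times\mathrm{GU}(V_0)^0)/F^\times$, and
$N$ is a Heisenberg group. The center $Z$ of $N$ is the root group of the highest root $\alpha$. In the simply
connected cover, $M'=B^1\times\mathrm{Spin}(V_0)$.

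Let $\varpi$ be the half-spin weight of the family of Lagrangians that meet $\C^6$ in odd dimension. Let
$\cE_v$ have highest weight $l\varpi$, with $l=k_v-6$. The minimum of $R(x)$ is $R_v=5$ for $v\in\Sigma$ and
$R_v=7$ otherwise. It is attained by two conjugate modules $A_v^\pm$, where $A_v^+$ has type $(5,0)$ or
$(6,1)$ respectively.

By \cite[Theorem 6.16]{VZ}, $A_v^\pm$ is the unique irreducible quotient of
\begin{equation}\label{eq:std}
 \Ind_P^G(\sigma_v^\pm\otimes|\alpha|^{5/2}),\qquad \sigma_v^\pm=D_{k_v}\otimes A_{0,v}.
\end{equation}
Here $D_{k_v}$ is a discrete series of weight $k_v$ for $v\in\Sigma$, and is $\Sym^{k_v-2}$ otherwise. The sign
specifies the holomorphy type of the infinite-dimensional factor.

Condition \eqref{eq:bound} holds for $\cS_v=\{\sigma_v^\pm\}$. To see this, take $x=\frac12\beta+x_0$, where
$\beta$ is a root of $B_v^1$ of the appropriate sign. The weights $\mu$ of $\wedge^p\fp_v\otimes\cE_v$ satisfy
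$(\mu,x)\le p+\frac32l$. On the other hand, each $K_v\cap M'_v$-type of $\sigma_v^\pm$ has a weight with
\[
 (\mu,x)\ge\begin{cases}\frac{k_v}2+(k_v-4)=5+\frac32l&(v\in\Sigma),\\[2pt]
 \frac{k_v-2}2+(k_v-1)=7+\frac32l&(v\notin\Sigma).\end{cases}
\]

\subsection{The group $G'$}
The half-spin representation containing $\wedge^3\VV$ has trivial Tits algebra. The corresponding variety of
Lagrangians therefore has points over every completion of $F$, and hence over $F$. So $V'$ is hyperbolic. Let $P'_j$ be the
stabilizer of an isotropic subspace of dimension $j$. For $P_2'$ we have $M'=\SL_2\times B'^1$, and the
boundary strata are Hilbert modular varieties.

Let $\cE'_v$ be the space of harmonic polynomials of degree $l=k_v-6$. There are two modules $A(x)$, denoted
$A_v'^\pm$, of types $(5,0)$ and $(0,5)$. The module $A_v'^+$ is the lowest weight module with lowest
$\U(6)$-type $\Sym^{k_v-2}\otimes\det$. Its constant terms are given by the Siegel operator:
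\begin{itemize}
\item along $P_3'$, one gets the finite-dimensional representation $\Sym^{k_v-2}$ of $\SL_3(B'_v)$ or its dual;
\item along $P_j'$ with $j\le2$, one gets the trivial representation of $\SL_j(B'_v)$ tensored with the lowest weight module of
$\SO^*(12-4j)$ with lowest type $\Sym^{k_v-2}\otimes\det$.
\end{itemize}
For $j=2$ the latter is a discrete series of weight $k_v$ tensored with $\Sym^{k_v-2}$. It satisfies \eqref{eq:bound} with
$R_v=5$, because $\frac{k_v}2+\frac{k_v-2}2=5+l$.

\subsection{The group $U$}
At a place of signature $(p,q)$, choose an orthogonal basis $e_1,\dots,e_6$ whose first $p$ vectors are
positive. Let $\cE_{U,v}$ have highest weight $\frac l2x_U$, where $x_U=(1,0,0,0,0,-1)$ and $l=k_v-6$. The
restriction of $\cE_v$ to $\GL_6$ is the sum of the representations $(\frac l2,i,i,j,j,-\frac l2)$. That of
$\cE'_v$ is the sum of the $(i,0,0,0,0,i-l)$. So $\cE_{U,v}$ occurs exactly once in each, even as a representation of $\SL_6$.

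Define $A_{U,v}$ and $w_U$ from $x_U$ as in \S\ref{ss:coh}. Then $A_{U,v}$ is a lowest weight module of type $(5,0)$,
with lowest $K_U$-type
\[
 \tau_U=(\tfrac l2+q,1,\dots,1;\,-1,\dots,-1,-\tfrac l2-p).
\]

\subsection{Archimedean theta lifts}\label{ss:archtheta}
We use the following cases of \cite{KV,Li1}.
\begin{itemize}
\item The representation $\Sym^{k-2}$ of $\SU(2)$ lifts to $\SO^*(2m)$ as the lowest weight module with lowest type
$\Sym^{k-2}\otimes\det$, or as its conjugate.
\item The representation $(\frac k2-1,1-\frac k2)$ of $\U(2)$ lifts to $A_{U,v}$ or its conjugate, for trivial splitting
characters.
\item For $k\ge m$, the holomorphic discrete series of weight $k$ lifts to the harmonic polynomials of degree $k-m$ on
$\mathrm O(2m,0)$. On $\mathrm O(2m-2,2)$ it lifts to a module of type $(1,1)$.
\item The antiholomorphic one lifts to $\mathrm O(2m-2,2)$ as the sum of the holomorphic and antiholomorphic discrete
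series of scalar weight $k+m-2$.
\end{itemize}

\section{Restriction of cohomological representations}\label{s:local}

Fix a real place $v$ and omit it from the notation. Put $e=0$ if $v\in\Sigma$ and $e=1$ otherwise. Let $\omega$ and
$\omega'$ be the cocycles of $A^+$ and $A'^+$. Let $\Omega\in\wedge^2\fp_U$ be a non-zero invariant element.

\begin{lem}\label{l:vector}
We have $\omega(\Omega^e\wedge w_U)\ne0$ and $\omega'(w_U)\neq0$.
\end{lem}

\begin{proof}
It is enough to find a $K$-conjugate of $w_x$ that is not orthogonal to $\Omega^e\wedge w_U$, respectively
$w_U$. Identify $\fg$ with $\wedge^2(\C^6\oplus\C^{6*})$. The five root vectors in $w_U$ are $e_1e_j^*$ for $j>p$ and $e_ie_6^*$ for $i\le p$.

For $\SO^*(12)$ we have $\fp^+=\wedge^2\langle e_1,\dots,e_p,e_{p+1}^*,\dots,e_6^*\rangle$. In the case of $G'$,
take the $x$ attached to the isotropic vector $e_1+e_6^*$. Then $\fu_x\cap\fp$ projects onto the span of the five
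root vectors. The vector $(e_1+e_6^*)^l$ projects to a highest weight vector of $\cE_U$. This proves the second
assertion.

In the case of $G$, take the $x$ attached to the Lagrangian
\[
 \Lambda=\langle e_1,\ e_6^*,\ e_2+e_4^*,\ e_3+e_5^*,\ e_4-e_2^*,\ e_5-e_3^*\rangle .
\]
Its $\GL_6$-orbit is open, so $\cE_{lx}$ has non-zero projection to $\cE_U$. The projection is fixed by the unipotent
radical of the stabilizer of $\langle e_1\rangle\subset\ker e_6^*$. It is therefore the highest weight line.

If $v\in\Sigma$, then $\fu_x\cap\fp=\Lambda\wedge e_6^*$ projects onto $\fp_U^+$. If $v\notin\Sigma$, then $\fu_x\cap\fp$ projects onto
the span of the five root vectors, the element $e_2e_5^*-e_3e_4^*$, and the adjoint of that element. The wedge of the last two
is not orthogonal to $\Omega$.
\end{proof}

\begin{lem}\label{l:test}
Let $T:A^+\to A_U$ be a non-zero homomorphism of $(\mathrm{Lie}\,U,K_U)$-modules. Then
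$T\omega(\Omega^e\wedge w_U)\ne0$. In particular $T$ is unique up to a scalar.
\end{lem}

\begin{proof}
By Lemma \ref{l:vector}, $\omega(\Omega^e\wedge w_U)$ generates a copy of $\tau_U$ in the lowest $K$-type of $A^+$.
Since $T$ is surjective, it is non-zero on some copy of $\tau_U$.

Let $v\in\Sigma$. The last coordinate of $\tau_U$ is the extreme $\SO(2)$-weight of $A^+$. So all copies lie in the lowest
$K$-type. That $K$-type has $\SO(10)$-highest weight $(\frac l2+1,\dots,\frac l2+1)$ and is multiplicity free under $\U(5)$. This settles the
first case.

Let $v\notin\Sigma$, so that $K=\U(6)$ and $K_U=\U(3)\times\U(3)$. Put $c=\frac k2-1$. Here
$\fu_x\cap\fp=\wedge^2\C^4\oplus\wedge^2\C^{2*}$. By the multiplicity bound \cite[Theorem 5.35]{KnV}, the $K$-types of
$A^+$ have multiplicity at most one and are among the
\[
 \tau(m_1,m_2,m_3)=\det\otimes\,(c+m_1,c+m_1,c+m_2,c+m_2,-c-m_3,-c-m_3),
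\]
where $m_1\ge m_2\ge0$ and $m_3\ge0$. In these coordinates $\tau_U=\det\otimes\,\Sym^c\boxtimes\Sym^c$.

For $\tau_U$ to occur we need $m_3=m_1+m_2$. Put $r=c+m_3$. The multiplicity is then the number of
Littlewood--Richardson tableaux of content $(c+r,r,r)$ and shape
\[
 (c+r+m_1,\,c+r+m_1,\,c+r+m_2,\,c+r+m_2)\,/\,(c+r,\,r,\,r).
\]
If $m_2>0$, the shape has a column of length four and there is no tableau. If $m_2=0$, the first three rows are forced
and the content determines the fourth. So $\tau_U$ occurs only in the $\tau(m,0,m)$, at most once in each. Let $\xi_m$ be
its highest weight vector there.

The highest root vectors of $\fp^+$ and of $\fp^-$ act injectively on $A^+$. Otherwise, by irreducibility, one of them
would act locally nilpotently. Then $A^+$ would be a highest or lowest weight module, which its type $(6,1)$ rules out.
Hence the action map
\[
 \fp^+\otimes\fp^-\otimes\tau(m-1,0,m-1)\longrightarrow\tau(m,0,m)
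\]
is a non-zero multiple of the Cartan product.

Let $\Delta=\sum X_i^+X_i^-$, summed over dual bases of $\fp_U^\pm$. As an element of $\operatorname{End}(\wedge^2\C^6)$ it is
the projector onto $\C^3\otimes\C^3$. This does not come from $\mathfrak{gl}_6$, so its Cartan component is non-zero. A Cartan
product of non-zero vectors is non-zero. Therefore $\Delta\xi_{m-1}$ is a non-zero multiple of $\xi_m$ plus a combination
of the $\xi_j$ with $j<m$.

Now $\Delta$ kills the lowest $K_U$-type of $A_U$, so $T\Delta\xi_{m-1}=0$. If $T\xi_0$ were zero, every $T\xi_m$ would vanish
by induction, which is impossible.
\end{proof}

\section{Cohomology classes and their boundary values}\label{s:boundary}

For $\epsilon\in\{\pm\}^{\Sigma_\infty}$ put $A^\epsilon=\bigotimes A_v^{\epsilon_v}$, and define $A'^\epsilon$ likewise. On
classes of type $A^\epsilon$ or $A'^\epsilon$ we let $h_v$ act by $\epsilon_v$. Put $R=5d+7(n-d)$.

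\begin{prop}\label{p:A}
Let $\cN'\subset H^{5n}(Y',\cE')$ be spanned by the classes of automorphic forms of the types $A'^\epsilon$ whose constant
terms along $P'_2$ belong to $\pi$ as functions on $\SL_2$. Then $\cN'$ is $\cG$-stable, and there is an equivariant injection
$\cN'\to\cM_\infty\otimes C'$. Under it, every $h_v$ acts through the first factor.
\end{prop}

\begin{proof}
Let $\cR'$ be the space spanned by all automorphic forms of the types $A'^\epsilon$. By \S\ref{ss:coh}, their classes span
$H^{5n}(Y',\cE')$.

A form in $\cR'$ has a Fourier expansion along $P_3'$, indexed by hermitian $3\times3$ matrices over $B'$. Since $A_v'^\pm$ is a theta
lift from $\SU(2)$, it is annihilated by the polynomials that vanish on matrices of rank at most one. So only such matrices occur.
Each of them is equivalent to one supported in a corner. Hence the constant term along $P'_2$ is injective on $\cR'$.

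The constant term along $P_3'$ vanishes. Indeed, arithmetic subgroups of $\SL_3(B')$ are Zariski dense, so they fix no
functional on $\bigotimes\Sym^{k_v-2}$. The constant terms along $P_2'$ are therefore cuspidal on $\SL_2$. Now apply Lemma
\ref{l:boundary} and take the preimage of $H^n(X,\V_k)_\pi\otimes C$.
\end{proof}

\begin{prop}\label{p:B}
Let $\cN\subset H^R(Y,\cE)$ be the space of classes of residual forms whose constant terms belong to $\pi_B$ as functions on
$B^1$. Then $\cN$ is $\cG$-stable, and there is an equivariant injection $\cN\to\cM_B\otimes C$. Under it, $h_v$ acts through
the first factor for $v\in\Sigma$, and through the second factor for $v\notin\Sigma$.
\end{prop}

\begin{proof}
By \S\ref{ss:coh}, $H^R(Y,\cE)=H_{\mathrm{cusp}}\oplus H_{\mathrm{res}}$, and only the $A^\epsilon$ contribute. The constant
term embeds a residual representation in a sum of modules $\Ind(\sigma\otimes|\alpha|^{-s})$, with $\sigma$ unitary and $s>0$
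\cite{MW}. We claim that for type $A^\epsilon$ this forces $s=\frac52$ and $\sigma_v=\sigma_v^{\epsilon_v}$.

At $v\in\Sigma$ the infinitesimal character is regular and integral, so the $\SL_2$-component of $\sigma_v$ is a discrete series
or is trivial. In either case the induced module embeds in the dual of a standard module. Comparing Langlands data
with \eqref{eq:std} gives the claim at $v$, including $s=\frac52$. At $v\notin\Sigma$, the Langlands exponents of a unitary
representation of $\SO^*(8)$ are at most $\frac52$. So the induced module again embeds in the dual of a standard module, and
the same comparison applies.

By Lemma \ref{l:boundary}, the kernel of restriction to the boundary is exactly $H_{\mathrm{cusp}}$. This subspace is
therefore $\cG$-stable. The boundary has dimension $d+6(n-d)$, which is less than $\dim Y-R=5d+8(n-d)$. So a general
$R$-dimensional complete intersection in the Baily--Borel compactification lies in $Y$. Integration over it gives a pairing on
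$H^R(Y,\cE)$ which $\cG$ preserves up to a character.

When one argument is cuspidal, this pairing is a multiple of the integral over $Y$ against a power of the K\"ahler form. It is
thus non-degenerate on $H_{\mathrm{cusp}}$, with orthogonal complement $H_{\mathrm{res}}$. So $H_{\mathrm{res}}$ is $\cG$-stable,
and Lemma \ref{l:boundary} gives the rest.
\end{proof}

\begin{lem}\label{l:cusp}
Let $f$ be a smooth vector in a residual representation of type $A^\epsilon$ on $G$, or a form of type $A'^\epsilon$ on $G'$.
Suppose that $f$ is fixed by the center $E_v^1$ of $U_v$ for some $v\in\Sigma$. Then its restriction to the unitary group is cuspidal.
\end{lem}

\begin{proof}
Let $N$ be the radical of $P$ or of $P_1'$, and $Z$ its center. The unipotent radical $N_U$ of the parabolic subgroup of $U$ satisfies
$Z\subset N_U\subset N$. At $v$ the form generates a highest or lowest weight module. So no non-trivial character of $N/Z$ occurs in it, and
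$f_{N_U}=f_N$.

It remains to see that $E^1_v$ fixes no vector in the representation of the Levi subgroup. For $G$, its weights on
$D_{k_v}$ have absolute value at least $k_v$, and those on $A_{0,v}$ have absolute value at most $k_v-4$. For $G'$, the group $U_{0,v}$ is
the maximal compact subgroup of $\SO^*(8)$, and all weights of its center have the same strict sign.
\end{proof}

Given $y\in\cN$ and $y'\in\cN'$, pull them back to $Y_U$ and project the coefficients to $\cE_U$. The group $E^1_v$ acts trivially on
$\fp_U$ and on $\cE_U$. So by Lemma \ref{l:cusp} both forms are rapidly decreasing, and their classes lie in the image of compactly
supported cohomology \cite{Bo}. Let $\Omega_v$ be the Chern form of the canonical bundle of the $v$th factor of the domain. Define
\[
 \mathcal B(y,y')=\int_{Y_U}y\wedge y'\wedge\bigwedge_{v\notin\Sigma}\Omega_v^3 .
\]
The projections to $\cE_U$ are unique up to scalars, so $\cG$ preserves $\mathcal B$ up to a character. By bidegrees, type
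$\epsilon$ can pair only with type $-\epsilon$. Thus
\begin{equation}\label{eq:h}
 \mathcal B(h_vy,y')+\mathcal B(y,h_vy')=0\qquad(v\in\Sigma_\infty).
\end{equation}

\begin{prop}\label{p:key}
For every $\epsilon$ there are an algebra $B'$, levels, and classes $y\in\cN$ of type $\epsilon$ and $y'\in\cN'$ such that
$\mathcal B(y,y')\neq0$.
\end{prop}

The next two sections prove this. It is a statement about differential forms, unaffected by reversing the complex
structure at some of the real places. So we may take all $\epsilon_v=+$.

\section{Theta lifting and a Fourier--Jacobi coefficient}\label{s:theta}

We use Howe duality and the unramified theta correspondence freely. We also use the following criterion, which goes back to Kudla
and Rallis; see \cite[\S9]{Ya}.
\begin{itemize}
\item[(P)] Let $\sigma$ be an irreducible cuspidal representation of a special orthogonal or unitary group in $m$ variables, with $m$ even.
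Suppose that the rightmost pole of its partial standard $L$-function is $s_0>1$. In the orthogonal case, an extension of $\sigma$ to
$\mathrm O(m)$ has a non-zero theta lift to $\mathrm{Sp}_{m-2s_0}$. In the unitary case, $\sigma$ has a non-zero theta lift to some unitary group in
$m+1-2s_0$ variables.
\end{itemize}

\subsection{The residual representation}
Let $J\subset B^\times\times\mathrm{GU}(V_0)^0$ be the group of pairs with equal similitude factors. These factors are totally positive. The image of $J$ in
$M$ is $\ker\alpha$.

The Weil representation of $\U(V_0)^0\times B^1$ extends to $J(\A)$, in such a way that theta functions are $J(F)$-invariant and
the usual formulas hold at almost all places. To see this, write $V_0=V_a\oplus V_a$ with $V_a=\langle1,a\rangle\otimes B$, and let $J_a\subset J$ be
the diagonal subgroup. Then $J=\U(V_0)^0J_a$, both on rational and on adelic points. Over $J_a$ the metaplectic cover is the square of a double cover, so it splits canonically. Over
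$\U(V_0)^0$ it is split by \cite{Ku}. Both splittings are automorphic, and both are the usual one at almost all places. By weak approximation
they are compatible everywhere.

Lift $\pi_B$ to $G_0$ by this similitude theta correspondence. All local lifts are non-zero, by \S\ref{ss:archtheta} and because
$V_0$ is hyperbolic at the finite places. So the lift is non-zero by the Rallis inner product formula in the convergent range \cite{Li2}. Let
$\cF_0$ be its twist by $t$. Its archimedean components are built from the $A_{0,v}$, and its Satake parameter in the representation $V_0$ is
$\pi_u\otimes[4]$.

\begin{lem}\label{l:F}
There is an irreducible residual representation $\cF$ of $G(\A)$, with constant terms in $\pi_B\otimes\cF_0$, which contains $\bigotimes A_v^+$. For almost all
$u$, its component $\cF_u$ is a subquotient of $I_u=\Ind_Q^G(\chi_u\circ2\varpi)$, where $Q$ is the maximal parabolic subgroup attached to $\varpi$.
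\end{lem}

\begin{proof}
Consider the Eisenstein series attached to $\pi_B\otimes\cF_0\otimes|\alpha|^s$. Outside a finite set $S$ of places, the intertwining operator acts on spherical vectors by
\[
 \frac{L^S(s-\frac32,\pi\times\pi)\,\zeta^S(2s)}{L^S(s+\frac52,\pi\times\pi)\,\zeta^S(2s+1)} .
\]
This has a pole at $s=\frac52$, and no local intertwining operator vanishes identically there. So the residue is non-zero. Let $\cF$ be an irreducible
summand. Its archimedean components are given by \eqref{eq:std}, and $G(F_\infty)$ permutes the types transitively.

At an unramified place take coordinates $\varepsilon_i$ with $\alpha=\varepsilon_1+\varepsilon_2$ and $2\varpi=\sum\varepsilon_i$. The parameter of $\cF_u$ is
\[
 \chi_u\circ(\varepsilon_1-\varepsilon_2+\varepsilon_3+\varepsilon_4+\varepsilon_5-\varepsilon_6)
 \quad\text{with exponents}\quad(\tfrac52,\tfrac52,\tfrac32,\tfrac12,-\tfrac12,\tfrac32).
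\]
Changing the signs of $\varepsilon_2$ and $\varepsilon_6$ gives the parameter of $I_u$.
\end{proof}

Let $\cF^+$ be the space of smooth vectors of type $\bigotimes A_v^+$ in $\cF$.

\subsection{The Fourier--Jacobi coefficient}
Call a character of $Z(F_v)$ \emph{positive} if it has the sign that occurs in lowest weight modules. Since $A_v^+$ is not a highest weight module, its
restriction to $Z(F_v)$ has some positive spectrum. Choose a non-zero $f\in\cF^+$ whose spectral support is positive at every real place. By real
approximation, $f$ does not vanish on $G(\A_f)$. Hence there is a character $\psi$ of $[Z]$, positive at all real places, for which the Fourier coefficient
$f\mapsto f^\psi(1)$ is non-zero on $\cF^+$.

Let $\vartheta_\varphi$ denote the theta functions on $[N\rtimes J]$ with central character $\psi$. Put
\[
 \kappa_{f,\varphi}(r)=\int_{[N]}f(nr)\,\overline{\vartheta_\varphi(nr)}\,dn\qquad(f\in\cF^+,\ r\in J(\A)).
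\]
The quotient $[J]$ is compact modulo the center. Let $\mathcal K$ be the closed span of these functions in $L^2$. It is non-zero.

\begin{prop}\label{p:FJ}
The functions in $\mathcal K$ are invariant under $B^1(\A)$, and so define functions on $[G_0]$. The pullbacks of its smooth vectors to
$\SO(q)$ include the theta lift $\theta_q(\tau)$ of some irreducible summand $\tau$ of $\pi|_{\SL_2}$ that is holomorphic at all real places.
\end{prop}

\begin{proof}
Let $u$ be an unramified place. The group $Z$ acts trivially on every $P$-orbit of Lagrangians except the open one. The stabilizer in $JN$ of a point of the open orbit is generated
by a Lagrangian subgroup of $N$ and the preimage of a parabolic subgroup $Q_0\subset G_0$. Here $Q_0$ stabilizes an isotropic line of $q$, and
$2\varpi$ restricts to the corresponding weight $2\varpi_0$. Mackey theory gives, as in \cite{We},
\[
 (I_u)_{Z,\psi}\simeq(\text{Weil representation})\otimes\Ind_{Q_0}^{G_0}(\chi_u\circ2\varpi_0).
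\]
So $B^1(F_u)$ acts trivially on $\mathcal K$, and by strong approximation so does $B^1(\A)$. The image of $J(\A)$ is
$G_0(F_\infty)^0G_0(\A_f)$, which surjects onto $[G_0]$.

The summands of the pullback to $\SO(q)$ have Satake parameters $\Ad\pi_u\oplus[5]$. Their $L$-functions have their rightmost pole at $s=3$. By (P), this
near equivalence class is spanned by the $\theta_q(\tau)$ with $\tau\subset\pi|_{\SL_2}$. By Howe duality and multiplicity one for $\SL_2$ \cite{Ra}, these are irreducible
and pairwise non-isomorphic. It remains to show that only holomorphic $\tau_v$ can occur. This is clear for $v\in\Sigma$.

Let $v\notin\Sigma$ and $k=k_v$. By the Iwasawa decomposition, some $\U(4)$-type of the lowest $K$-type of $A_v^+$ must occur in the tensor product of $\theta(\tau_v)$
with the Weil representation. Such a type has all its entries between $2-\frac k2$ and $\frac k2$. Since $\psi$ is positive, the Weil
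representation has types $\det\otimes\,(\nu_1,\nu_2,0,0)$ with $\nu_i\ge0$.

If $\tau_v$ were antiholomorphic, each type of $\theta(\tau_v)$ would have all entries at least $\frac k2+1$, or all entries at most $-\frac k2-1$. The types of the tensor
product would then have first entry greater than $\frac k2$, or third entry at most $-\frac k2$. Both are impossible.
\end{proof}

\section{Non-vanishing of the pairing}\label{s:nonvanishing}

For unitary dual pairs of even dimensions we use trivial splitting characters. We realize them on $\Hom_E(\VV,W)$, so that a
scalar $(z,z)$ acts trivially. For lines we choose splittings compatible with the orthogonal sums below. We write $W^-$ for $W$ with the opposite
form.

As a symplectic space for $\psi$, the quotient $N/Z$ is $\Hom_E(\VV_0,W_B)$, for a plane $W_B$ with $\SU(W_B)=B^1$. The subgroup $N_U$ determines a decomposition
$W_B=W_2\oplus W_3$ into lines, with $N_U/Z=\Hom_E(\VV_0,W_2)$. The lines $W_2$ and $W_3$ have opposite signs exactly at the places in $\Sigma$.

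\subsection{A period on $U_0$}

\begin{prop}\label{p:period}
There are a line $W_1$, characters $\eta$ and $\beta$ of $[E^1]$, a function $\kappa=\kappa_{f,\varphi}$, and Schwartz functions $\varphi_1,\varphi_3$ with the
following properties. The plane $W=W_1\oplus W_2$ is totally definite, $\eta_\infty=1$, $\beta_\infty\ne1$, and
\begin{equation}\label{eq:period}
 \int_{[E^1\times E^1]}\int_{[U_0]}\kappa(g)\,\eta(\det g)^{-1}\,\theta_{\varphi_3}(g,z_3)\,
 \overline{\theta_{\varphi_1}(g,z_1)}\,\beta(z_1z_3)^{-1}\,dg\,dz_1\,dz_3\neq0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a dihedral lift in the restriction to $\SO(q_6)$.}
Choose a multiple $q_2'$ of $q_2$ such that $q_4=q_2\oplus q_2'$ is similar to the norm form of $B_0$. The lift of $\tau$ to $\mathrm O(q_4)$ is non-zero. This follows from Shimizu's theorem
\cite{Sh}, since $\GL_2(\A_f)$ permutes the holomorphic summands of $\pi|_{\SL_2}$ transitively and every finite idele is a similitude factor of $q_4$.

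At $v$ this lift is the space of harmonic polynomials of degree $k_v-2\ge4$. It contains all four weights $(\pm2,\pm2)$ of $\SO(q_2)\times\SO(q_2')$. Prescribe such a weight at each real
place. By real approximation, some form of that weight is non-zero at $1$. Expand it along $[\SO(q'_2)]$. We get a character $\mu$ of $[E^1]$, of the prescribed weights $\pm2$, such that
\[
 \int_{[\SL_2]}\phi\cdot\overline{\theta_2\,\phi_\mu}\ne0 .
\]
Here $\phi\in\tau$, the form $\phi_\mu$ lies in the dihedral cuspidal representation $\tau_\mu$ of holomorphic weight $3$ lifted from $\mu$, and $\theta_2$ is a theta function of
$q_2$ of the prescribed weights.

The lift $\theta_{q_6}(\tau_\mu)$ is non-zero by \cite{Li2}. Its lift back to $\SL_2$ is $\tau_\mu$, by Howe duality and multiplicity one. The seesaw for $q=q_6\oplus q_2$ now gives a vector
of $\theta_q(\tau)$, of the prescribed $\SO(q_2)$-weights, whose restriction to $\SO(q_6)$ is not orthogonal to $\theta_{q_6}(\tau_\mu)$. After translating, the same holds on
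$\SU(\VV_0)$.

\emph{Step 2: extension to $U_0$.}
Extend $\mu$ to a Hecke character $\tilde\mu$ of $E$. The forms in $\theta_{q_6}(\tau_\mu)$ extend to forms $\tilde\xi$ on $\mathrm{GSO}(q_6)$, lying in a similitude lift with central
character $\tilde\mu|_{\A^\times}$. For $g\in U_0$ choose $b\in E^\times$ with $\bar b/b=\det g$. Then $b\wedge^2g$ is a similitude of $q_6$ \cite[\S5.2]{IP}, and
\[
 \xi(g)=\tilde\mu(b)^{-1}\,\tilde\xi(b\wedge^2g)
\]
is an automorphic form on $U_0$.

At a split unramified place write $\tilde\mu=(\mu_1,\mu_2)$ and take $b=(1,\det g)$. The unitary part of the inducing character of $\xi$ is
\[
 \mu_1(t_1t_2)\,\mu_2(t_3t_4)\,\mu_2(t_1t_2t_3t_4)^{-1}=\mu(t_1t_2).
\]
At an inert unramified place it is trivial. The exponents are $\pm\frac12$, as in \cite[\S11.3]{IP}. So the representations $\Xi$ generated by the $\xi$ have parameter
$\mu[2]\oplus[2]$. Their central character $\mu^2$ has weights $\pm4$.

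Choose the $\SO(q_2)$-weights in Step 1 so that the vector of $\theta_q(\tau)$ has these same weights under the center of $U_0$. By Proposition \ref{p:FJ} it comes from some
$\kappa\in\mathcal K$ of those weights. Expanding $\kappa\bar\xi$ along the determinant, we find $\eta$ with $\eta_\infty=1$ such that $\kappa\cdot\eta(\det)^{-1}$ has a non-zero component
isomorphic to some irreducible $\Xi$.

\emph{Step 3: a unitary theta lift.}
By (P) with $s_0=\frac32$, this component has a non-zero integral against the theta kernel of some plane $W''$. The lift has parameter $\mu^{\pm1}[2]$. So it is
$\beta\circ\det$ with $\beta=\mu^{\pm1}$.

For $v\notin\Sigma$ the module $\Xi_v$ has type $(1,1)$. It is neither a highest nor a lowest weight module, so $W''_v$ is indefinite. For $v\in\Sigma$ we have
$\Xi_v=\det^{\pm1}$. So $W_v''$ is definite, with a sign determined by that of the weight of $\mu_v$. We choose that weight so that this is the sign of $W_3$.

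A hermitian plane represents every element allowed by its signatures. Hence $W''=W_3\oplus W_1^-$ for a line $W_1$. At every real place, $W_1$ has the same sign as $W_2$.

The closed span of the lifts of $\mathcal K\cdot\eta(\det)^{-1}$ to $\U(W'')$ contains $\beta\circ\det$. All the quotients involved are compact, so after convolution with a test function
the periods are continuous in $L^2$. Therefore \eqref{eq:period} is non-zero for some $\kappa_{f,\varphi}$ and some $\varphi_3\otimes\bar\varphi_1$.
\end{proof}

\subsection{Descent in the Witt tower}
Let $B'$ be the totally definite algebra with $B'^1=\SU(W)$.

\begin{prop}\label{p:tower}
There are $f\in\cF^+$ and an irreducible automorphic representation $\tau'$ of $\U(W)$ such that $f|_U\cdot\eta(\det)^{-1}$ is cuspidal and is not orthogonal to the theta lift of
$\tau'$. The restriction of $\tau'$ to $B'^1$ lies in that of $\pi_{B'}$, and $\tau'_v$ has highest weight $(\frac{k_v}2-1,1-\frac{k_v}2)$.
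\end{prop}

\begin{proof}
\emph{Step 1: a Fourier--Jacobi period on $U$.}
Take a Schwartz function $\varphi_2$ for $W_2$ of norm one. For $f\in\cF^+$ put
\[
 \mathcal P(f)=\int_{[E^1]}\int_{[N_UU_0]}f(ng)\,\eta(\det g)^{-1}\,
 \overline{\vartheta_{\varphi_2}(ng)\,\theta_{\varphi_1}(g,z_1)}\;\beta(z_1)^{-1}\,dn\,dg\,dz_1 .
\]
Schwartz functions on $N(\A)$ realize all rank one operators between Schwartz vectors of the Weil representation. Convolving with one of them, we may assume that
$f^\psi=\vartheta_{\varphi_2\otimes\varphi_3}\cdot\kappa$ on $N(\A)J(\A)$.

A central element $z$ of $U$ is the product of the scalar $z\in U_0$ and the element $(z,z^{-1})\in\SU(W_2\oplus W_3)=B^1$. Hence
\[
 f^\psi(ngz)=\vartheta_{\varphi_2}(ng)\,\theta_{\varphi_3}(g,z^{-2})\,\kappa(gz)\qquad(n\in N_U,\ g\in U_0).
\]
Put $f_0=\int_{[E^1]}\eta(z)^{-4}\,z\cdot f\,dz$. In $\mathcal P(f_0)$ replace $g$ by $gz^{-1}$, and then take $(z^{-1},zz_1)$ as the new variables $(z_3,z_1)$. The result is exactly
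\eqref{eq:period}, so $\mathcal P(f_0)\neq0$.

Since $\eta_\infty=1$, Lemma \ref{l:cusp} shows that $f_0|_U\cdot\eta(\det)^{-1}$ is cuspidal. Choose an isotypic component of it, of type $\Pi$, on which the period is non-zero. The central
character of $\Pi$ is $\eta^{-2}$.

\emph{Step 2: the parameter of $\Pi$ at split places.}
Let $u$ be unramified and split in $E$. The $\GL_6$-orbits on our family of Lagrangians are indexed by the odd numbers $i,j$ giving the dimensions of the intersections with $F_u^6$ and
$F_u^{6*}$. The stabilizer is obtained from the parabolic subgroup of type $(i,2r,j)$ by replacing $\GL_{2r}$ with $\mathrm{Sp}_{2r}$.

The corresponding piece of $I_u$ is induced from a character of $\GL_i$, the space $C_c^\infty(\GL_{2r}/\mathrm{Sp}_{2r})$, and a character of $\GL_j$. The first character has exponent
$\frac52-\frac{6-i}2=\frac{i-1}2$, so its parameter is $\chi_u,\chi_u|\cdot|,\dots,\chi_u|\cdot|^{i-1}$. The last is dual to one of the same form. The unramified spectrum of the middle factor
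consists of sums of blocks $\nu[2]$ \cite{HS}. Since $i$ and $j$ are odd, the parameter of $\Pi_u$ has the form
\begin{equation}\label{eq:sat}
 \eta_u^{-1}\pi_u\oplus\nu_1[2]\oplus\nu_2[2].
\end{equation}

\emph{Step 3: the lift to the next space in the tower.}
Let $W^+$ be the sum of $W$ and a hyperbolic plane. In the mixed model, the theta kernel for $(\VV,W^+)$ is a sum over $x\in\VV$ of kernels for $(\VV,W)$. Take its Fourier coefficient along the
unipotent radical of $\U(W^+)$, for the character attached to a vector $y\in W_2$ whose norm corresponds to $\psi$. Only non-zero isotropic $x$ contribute, and they form one orbit with
stabilizer $N_UU_0$.

Now take the component on which $\U(W_1)=\U(y^\perp)$ acts by $\beta$. The coefficient of the lift unfolds to an integral, over $N_UU_0(\A)\backslash U(\A)$, of translates of the
period $\mathcal P$ against an arbitrary Schwartz function of $x$. It is therefore non-zero for some choice of data.

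\emph{Step 4: the lift to $W$.}
Suppose that the lift of the $\Pi$-component to $\U(W)$ vanishes. By the tower property its lift to $\U(W^+)$ is cuspidal. So we get a unitary representation $\Pi'$ with the Fourier coefficient just
described. Choose $u$ as in Step 2 with $\beta_u^2\ne1$; this is possible since $\beta_\infty\ne1$.

Up to duality, the parameter of $\Pi'_u$ is \eqref{eq:sat} with $[2]$ removed. There are two possibilities. If $\{\nu_1,\nu_2\}=\{|\cdot|,|\cdot|^{-1}\}$, the result is
$\eta_u^{-1}\pi_u\oplus|\cdot|^{3/2}\oplus|\cdot|^{-3/2}$, which is not unitary \cite{Ta}.

Otherwise one of the $\nu_i$ is trivial, and the result is $\eta_u^{-1}\pi_u\oplus\nu[2]$. The central character gives $\nu^2=1$. The twist $\Pi_u'\otimes\nu$ is a theta lift from $\GL_2$. In the
mixed model of that lift, the Fourier coefficient attached to $y$ factors through evaluation at $y$ in $\cS(W_u)$. The group $\U(y^\perp)$ fixes this evaluation. So $\U(y^\perp)$ acts on the
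coefficient of $\Pi'_u$ by $\nu$. Thus $\beta_u=\nu$, contradicting $\beta_u^2\neq1$.

Hence the $\Pi$-component, and so $f_0\cdot\eta(\det)^{-1}$, is not orthogonal to the lift of some $\tau'$ on $\U(W)$. At split places the parameter of $\Pi_u$ is that of $\tau'_u$, or its dual, plus $[4]$.
Comparing the unitary entries with \eqref{eq:sat} gives $\Ad\tau'_u=\Ad\pi_u$.

The two adjoint Galois representations therefore agree over $E$. They are irreducible there and have trivial determinant, so they agree over $F$. By \cite{LL,Ra}, $\tau'|_{B'^1}$ comes from $\pi$. Its
archimedean components are as stated, because the central character is trivial at infinity.
\end{proof}

\subsection{Proof of Proposition \ref{p:key}}
The plane $W$ is definite with the sign of $W_2$, and $\psi$ is positive. So by \S\ref{ss:archtheta} the lift of $\tau'$ has archimedean component $\bigotimes A_{U,v}$. Fixing the finite components of
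the vectors in Proposition \ref{p:tower} gives a non-zero map $\bigotimes A_v^+\to\bigotimes A_{U,v}$.

Let $y$ and $\zeta$ be the differential forms attached to these finite components. By Lemma \ref{l:test} at each place, $\eta(\det)^{-1}y$ has non-zero inner product with
$\zeta\wedge\bigwedge_{v\notin\Sigma}\Omega_v$ on the locally symmetric space of $U$. The form $\zeta$ is primitive of degree $5$ at each place, and the domain of $\U(3,3)$ has dimension $9$. So this inner
product is a non-zero multiple of
\[
 \int\eta(\det)^{-1}\,y\wedge\bar\zeta\wedge\bigwedge_{v\notin\Sigma}\Omega_v^3 .
\]
Some connected component contributes a non-zero amount. After translating, we may assume that it is $Y_U$. By Lemma \ref{l:F} we have $y\in\cN$.

On $\SU(\VV)\times B'^1$, the theta kernel for $(\VV,W)$ is the restriction of the kernel for $(V',B')$. The integral over $[\U(W)]$ is a finite sum of integrals over translates of $[B'^1]$. So our copy of
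$\bigotimes A_{U,v}$ is the restriction of the $E^1_\infty$-invariant part of a copy of $\bigotimes A_v'^+$ made of theta lifts from $\pi_{B'}$ to $G'$.

Let $y'$ be the differential form attached to this copy. Its constant terms along $P_2'$ are theta lifts of $\pi_{B'}$ to $\SL_2\times B'^1$, so they belong to $\pi$. Thus $y'$ and $\bar y'$ lie in $\cN'$. The
$E_v^1$-invariant part of the lowest $K$-type of $A_v'^+$ is $\tau_U$. By Lemma \ref{l:vector}, the restriction of $y'$, projected to $\cE_U$, is therefore a non-zero multiple of $\zeta$. Hence
$\mathcal B(y,\bar y')\neq0$. \qed

\section{Hodge--Tate classes and the proof of the main theorem}\label{s:proof}

Let $\ff$ be the free complex Lie algebra on the symbols $(g,v)$, with $g\in\cG$ and $v\in\Sigma_\infty$. Let $\ff_\Sigma$ be the subalgebra generated by the symbols with $v\in\Sigma$. On each space where
$h_v$ is defined, we let $(g,v)$ act as $gh_vg^{-1}$.

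\begin{lem}\label{l:ss}
The $\ff_{\Sigma_B}$-module $\cM_B$ is semisimple, and the map $\ff_{\{v\}}\to\mathfrak{sl}(\cM_v)$ is surjective.
\end{lem}

\begin{proof}
The image of $\cG$ in $\GL(\cM_B)$ preserves the polarization up to scalars and contains the Weil operator. It is stable under complex conjugation, because all embeddings $\iota$ are included. So, up to
scalars, it is stable under adjoints for the Hodge metric. The $h_v$ are self-adjoint. Hence the image of $\ff_{\Sigma_B}$ is stable under adjoints, which gives the first assertion.

Since $\pi$ is not dihedral, the Zariski closure of the image of any open subgroup under $\rho_\lambda$ contains $\SL_2$. So the conjugates of $h_v$ span $\mathfrak{sl}(\cM_v)$.
\end{proof}

\begin{prop}\label{p:iso}
For every $B$, the $\ff_{\Sigma_B}$-modules $\cM_B$ and $\bigotimes_{v\in\Sigma_B}\cM_v$ are isomorphic and irreducible.
\end{prop}

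\begin{proof}
Let $B$ be a division algebra. For each $\epsilon$ take the data of Proposition \ref{p:key}. Let $Q_\epsilon$ and $Q'_\epsilon$ be the quotients of $\cN$ and $\cN'$ by the left and right kernels of $\mathcal B$. By
\eqref{eq:h}, and since $\cG$ preserves $\mathcal B$ up to a character, they are dual $\ff$-modules. The $h_v$ have the joint eigenvalue $\epsilon$ on $Q_\epsilon$ and $-\epsilon$ on $Q'_\epsilon$.

By Proposition \ref{p:A}, $Q'_\epsilon$ is a subquotient of a sum of copies of $\cM_\infty$. The joint eigenspaces in $\cM_\infty$ are lines, so an irreducible summand is determined by any one of its
eigenvalues. Every summand therefore occurs in some $Q'_\epsilon$. Consequently an element of $\ff$ kills $\cM_\infty$ if and only if it kills all the $Q_\epsilon$. In the same way, by Proposition \ref{p:B}, an element
of $\ff_{\Sigma_B}$ kills $\cM_B$ if and only if it kills all the $Q_\epsilon$.

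Apply this to the algebra defining $H_v$. By Proposition \ref{p:B}, $\ff_{\{v\}}$ acts on $\cN$ through $\mathfrak{sl}(\cM_v)$. It commutes there with $\ff_{\{w\}}$ for $w\ne v$, since the two act on
different tensor factors. The same relations then hold on $\cM_\infty$. Letting $v$ vary, we see that $\ff$ acts on $\cM_\infty$ through $\prod_v\mathfrak{sl}(\cM_v)$.

Now apply it to an arbitrary division algebra $B$. We find that $\ff_{\Sigma_B}$ acts on $\cM_B$ through $\prod_{v\in\Sigma_B}\mathfrak{sl}(\cM_v)$. In both cases the weights are $(\pm1,\dots,\pm1)$, each with
multiplicity one. So the module is the tensor product of the standard representations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Put $T=\Hom_L(\bigotimes_{v\in\Sigma_B}H_v,H_B)$. By Proposition \ref{p:iso}, the $\ff_{\Sigma_B}$-invariants in $T\otimes_L\C$ form a line, spanned by an isomorphism $\xi_0$. The group $\cG$ permutes the
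operators $gh_vg^{-1}$, so it acts on this line by a character.

The polarizations of the source and the target are invariant under $\ff_{\Sigma_B}$. By irreducibility, $\xi_0$ matches them up to a scalar. Both take values in $\C(-d)$, so the character has order at most two.
Thus $\xi_0$ is fixed by the Mumford--Tate group, which is connected. It is also fixed by an open subgroup of the Galois group, for every $\ell$ and every $\iota$.

The subspace of $T\otimes_L\C$ defined by these conditions is stable under $\operatorname{Aut}(\C/L)$. It is therefore defined over $L$. It contains an isomorphism, so it contains an $L$-rational isomorphism $\xi$.
This $\xi$ is a Hodge class. It is a Tate class for every $\lambda$, since every $\lambda$ arises from some $\iota$.

By a theorem of Serre \cite{Se}, there is a finite extension $F_\pi/F^c$ over which the Zariski closure of the image of $\bigoplus_v\rho^v_\lambda$ is connected for all $\lambda$. By \eqref{eq:ti}, every Tate class in
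$T_\lambda$ is fixed by $\Gal(\overline\Q/F_\pi)$. If $\pi$ is in general position, Goursat's lemma shows that the closure over $F^c$ is the group of tuples in $\GL_2^n$ with equal determinants. This group is connected, so
we may take $F_\pi=F^c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{thm} identifies $\bigotimes_iH_{B_i}$ with $\bigotimes_vH_v^{\otimes2m_v}$. The invariants of $\prod_v\SL(H_v)$ in this space have the stated dimension. They are spanned by products of the
polarizations of the $H_v$. After twisting by $m$ they are therefore Galois invariant Hodge classes. In general position the connected monodromy group contains $\prod_v\SL(H_{v,\lambda})$, so there are no other Tate
classes.
\end{proof}

\begin{thebibliography}{KnV}
\bibitem[Bl]{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, arXiv:math/0511007.
\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, Progr. Math. 14 (1981), 21--55.
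\bibitem[BC]{BC} A. Borel and W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem[BL]{BL} J.-L. Brylinski and J.-P. Labesse, \emph{Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'ENS 17 (1984).
\bibitem[Ca]{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'ENS 19 (1986).
\bibitem[CG]{CG} G. Chenevier and W. T. Gan, \emph{Triality and functoriality}, arXiv:2510.21169.
\bibitem[DF]{DF} H. Darmon and M. Fornea, \emph{Mock plectic points}, arXiv:2310.16758.
\bibitem[Ha]{Ha} M. Harris, \emph{$L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms}, J. Amer. Math. Soc. 6 (1993).
\bibitem[HS]{HS} Y. Hironaka and F. Sato, \emph{Spherical functions and local densities of alternating forms}, Amer. J. Math. 110 (1988).
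\bibitem[IP]{IP} A. Ichino and K. Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, Forum Math. Pi 11 (2023); arXiv:1806.10563.
\bibitem[Ik]{Ik} T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. 154 (2001).
\bibitem[KV]{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[KnV]{KnV} A. Knapp and D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton, 1995.
\bibitem[Ku]{Ku} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
\bibitem[LL]{LL} J.-P. Labesse and R. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).
\bibitem[Li1]{Li1} J.-S. Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. 61 (1990).
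\bibitem[Li2]{Li2} J.-S. Li, \emph{Nonvanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).
\bibitem[Lo]{Lo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).
\bibitem[Mi]{Mi} J. Milne, \emph{The action of an automorphism of $\C$ on a Shimura variety and a special point}, Progr. Math. 35 (1983).
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'ENS 51 (2018).
\bibitem[NS]{NS} J. Nekov\'a\v r and A. Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).
\bibitem[Od]{Od} T. Oda, \emph{Periods of Hilbert modular surfaces}, Progr. Math. 19, 1982.
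\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).
\bibitem[Re]{Re} H. Reimann, \emph{The semi-simple zeta function of quaternionic Shimura varieties}, Lecture Notes in Math. 1657, 1997.
\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[SS]{SS} L. Saper and M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990).
\bibitem[Sch]{Sch} J. Schwermer, \emph{Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen}, Lecture Notes in Math. 988, 1983.
\bibitem[Se]{Se} J.-P. Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, {\OE}uvres IV, no. 133.
\bibitem[Sh]{Sh} H. Shimizu, \emph{Theta series and automorphic forms on $\GL_2$}, J. Math. Soc. Japan 24 (1972).
\bibitem[Ta]{Ta} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group}, Ann. Sci. \'ENS 19 (1986).
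\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. 53 (1984).
\bibitem[We]{We} M. Weissman, \emph{The Fourier--Jacobi map and small representations}, Represent. Theory 7 (2003).
\bibitem[Ya]{Ya} S. Yamana, \emph{$L$-functions and theta correspondence for classical groups}, Invent. Math. 196 (2014).
\bibitem[Yo]{Yo} H. Yoshida, \emph{On a conjecture of Shimura concerning periods of Hilbert modular forms}, Amer. J. Math. 117 (1995).
\end{thebibliography}
\end{document}
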